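\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\scri}{\mathscr{I}^+}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\ebar}{\bar\eth}
\newcommand{\tho}{\text{\th}}
\newcommand{\Oi}{O_{\mathrm{int}}}
\newcommand{\dd}{\mathrm{d}}

\title{Price's law for the Einstein vacuum equations near Kerr\\ in the full subextremal range $|a|<M$}
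\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the late time asymptotics of the curvature of a solution of the nonlinear Einstein vacuum equations which settles down to a subextremal Kerr black hole. We assume weak decay estimates, of the kind provided by the nonlinear stability theorem, and smoothness of an initial piece of null infinity. No symmetry or smallness is needed. The two radiative components of the Weyl tensor have a $t^{-6}$ tail, whose amplitude is an explicit multiple of the Newman--Penrose constants. For initial data which coincide with Kerr data outside a compact set these constants vanish, and we obtain an expansion starting at order $t^{-7}$. For such data the decay predicted by the linear Price law therefore holds in the nonlinear theory, although scalar models had suggested the loss of one power.

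The proof rests on an exact homogeneous Teukolsky equation, valid in a tetrad adapted to the curvature. We compare it alternately with the Kerr operator at zero energy and with the Minkowski operator.
\end{abstract}

\tableofcontents

\section{Introduction}
After the ringdown, a perturbed black hole approaches its final state at an inverse polynomial rate. This rate was predicted by Price \cite{Price}, and for linear fields on a fixed background it is now a theorem; see \cite{Tataru,AAG,HintzPrice} for scalar waves. Linear gravitational perturbations of Kerr are governed by the Teukolsky equation \cite{Teukolsky} of spin $s=\pm2$. Ma--Zhang \cite{MZ} and, unconditionally for all $|a|<M$, Millet \cite{Millet} proved that its solutions with compactly supported data decay like $t^{-7}$ in spatially compact regions, and computed the leading term.

Much less is known for the Einstein equations themselves. Following \cite{DHRT,KS,GKS}, the nonlinear stability of Kerr in the full subextremal range has recently been obtained by Hintz \cite{Hintz} and Szeftel \cite{Szeftel}. The resulting rates are far from those of Price: in \cite{Hintz} the metric converges like $t^{-2-\epsilon}$, with an improvement to $t^{-3}$. The exact rate matters in the black hole interior. Gurriaran \cite{Gurriaran} and Luk--Sbierski \cite{LS} deduce that the Cauchy horizon is singular from assumptions on the tail near the event horizon.

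There are reasons to doubt that the nonlinear rate is the linear one. On a dynamical black hole, a scalar harmonic of degree $\ell\geq1$ generically decays like $t^{-2\ell-2}$, one power more slowly than in Price's law, even for compactly supported data. This was observed by Bizo\'n--Chmaj--Rostworowski \cite{BCR} and proved by Luk--Oh \cite{LO} and Gajic--Kehrberger \cite{GK}. Taking $\ell=2$ as a model, Luk--Oh suggested that generic vacuum black holes settle down at the rate $t^{-6}$. The same rate is expected in \cite{Gurriaran} for sufficiently rapidly decaying data. Recent perturbative studies of nonlinear gravitational tails include \cite{Ro1,Ro2}.

We show that the coefficient of $t^{-6}$ is a conserved quantity of the nonlinear theory. It is given by the five complex constants of Newman--Penrose \cite{NP}. Thus the $t^{-6}$ tail is present exactly when these constants are nonzero initially, and the evolution cannot create it. The relation between such constants and tails is well known for scalar and linear fields \cite{GWS,AAG,GK2}. For vacuum spacetimes without black holes and with a regular point $i^+$, the constants are the value of the rescaled Weyl spinor at $i^+$ \cite{NP,FS}. Our result is a counterpart of this fact for black holes, where $i^+$ is singular.

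\subsection{Main results}
Let $g_K$ be a Kerr metric with $|a|<M$, written in the coordinates $(t,r,\omega)$ of \cite[Section 2.1]{Millet}. Our $t$ is the function denoted by $\mathfrak t$ there. Its level sets cross the future event horizon $r=r_+$, and for large $r$ it is the retarded time. Fix $r_0<r_+$ close to $r_+$, and let $g$ be a smooth Lorentzian metric with $\mathrm{Ric}(g)=0$ on
\[
\mathcal M=\{t\geq1,\ r\geq r_0,\ t+r\geq C_0\}.
\]
We measure tensors in the frame $\partial_t,\partial_r,r^{-1}\partial_\omega$. The letter $Z$ denotes an arbitrary product of $t\partial_t$, $r\partial_r$ and angular derivatives. We assume that for some $\alpha>\frac12$, $\mu>1$ and $\nu>0$:
\begin{enumerate}[label=(H\arabic*)]
\item $|Z(g-g_K)|\leq C_Z\, r^{-\alpha}\big(\frac r{t+r}\big)^{\mu}$ on $\mathcal M$.
\item $|Z\,g^{-1}(\dd t,\dd t)|\leq C_Z\,t^{-\alpha}\big(\frac tr\big)^{1+\nu}$ for $r\geq t$.
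\item For some $R_0$, the region $\{t\leq3,\ r\geq R_0\}$ is isometric to a subset of a vacuum spacetime with a smooth conformal boundary $\scri$ with spherical sections. Every future complete null geodesic contained in this region ends on $\scri$.
\end{enumerate}
Hypothesis (H1) asks for decay slightly better than $t^{-1}$ near the black hole and $r^{-1/2}$ in the wave zone. Hypothesis (H2) says that $t$ is asymptotically a retarded time for $g$. Hypothesis (H3) is a condition on the initial data near infinity.

In Section \ref{secScri} we modify the coordinates in $r\geq t$ so that they are Bondi coordinates near $\scri$; the theorems refer to these coordinates. In Section \ref{secFrame} we construct, for large $t$, a null tetrad of $g$ which approaches the principal tetrad of $g_K$ and in which the Weyl scalars $\Psi_1,\Psi_3$ vanish. We write
\[
\Phi_{2}=\Psi_0,\qquad \Phi_{-2}=\Psi_4\qquad\text{in this tetrad.}
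\]
These scalars measure the failure of $g$ to be of Petrov type D. Their linearizations at Kerr are the Teukolsky scalars.

Let $\Y_{s,\ell}$ be the space of spherical harmonics of spin weight $s$ and degree $\ell$. The Newman--Penrose constants form an element $Q\in\Y_{2,2}$, see \eqref{defQ}. For $Y\in\Y_{s,2}$, let $S_s[Y]$ be the stationary Teukolsky solution on $g_K$ which is smooth across the horizon and tends to $Y$ as $r\to\infty$. Finally, put
\[
F_{s,\ell}=\frac{r^{\ell-2}}{t^{\ell+1-s}(t+2r)^{\ell+1+s}}.
\]

\begin{theorem}\label{thm1}
Assume (H1)--(H3), and set $Q_2=-\frac{64}5Q$ and $Q_{-2}=-\frac8{15}\ebar^4Q$. There exists $\delta>0$ such that, for $s=\pm2$, large $t$ and all $r\geq r_0$,
\[
\big|Z\big(\Phi_s-F_{s,2}\,S_s[Q_s]\big)\big|\leq C_Z\,t^{-6-\delta}\Big(\frac t{t+r}\Big)^{3+s}.
\]
In particular $\Phi_s=t^{-6}S_s[Q_s]+O(t^{-6-\delta})$ in spatially compact regions. The Bondi waveform $\Psi_4^0=\lim_{r\to\infty}r\Psi_4$ satisfies $\Psi_4^0=-\frac4{15}\ebar^4Q\;t^{-5}+O(t^{-5-\delta})$.
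\end{theorem}

\begin{theorem}\label{thm2}
Assume (H1)--(H3) and $Q=0$. There exist $\delta>0$, $Y_s\in\Y_{s,2}$ and $Y'_s\in\Y_{s,3}$ such that
\[
\big|Z\big(\Phi_s-(\partial_tF_{s,2})\,S_s[Y_s]-F_{s,3}Y'_s\big)\big|\leq C_Z\,t^{-7-\delta}\Big(\frac t{t+r}\Big)^{3+s}.
\]
In particular $\Phi_s=-6t^{-7}S_s[Y_s]+O(t^{-7-\delta})$ in spatially compact regions. Moreover $\Psi_4^0=O(t^{-6})$. The condition $Q=0$ holds whenever the spacetime in (H3) is a Kerr exterior.
\end{theorem}

The nonlinear analogue of compactly supported data consists of data which equal Kerr data outside a compact set. Such data exist by \cite{CD}.

\begin{coro}\label{coro}
Consider vacuum initial data which equal Kerr data outside a large ball $K$. Suppose that their development contains a region $\mathcal M$ satisfying (H1) and (H2), with the origin of $t$ so early that $\{t\leq 3,\ r\geq R_0\}$ does not meet the causal future of $K$. Then the conclusions of Theorem \ref{thm2} hold. In particular $\Phi_{\pm2}=O(t^{-7})$ in spatially compact regions.
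\end{coro}

\begin{remark}
The corollary is designed for the solutions of Hintz \cite[Theorem 1.1]{Hintz}. These arise from all such data which are close, in a high Sobolev norm, to the data of a subextremal Kerr metric. There $g-g_K$ decays like $r^{-1}(r/t)^{2+\epsilon}$ for $r\ll t$, like $t^{-1}\log t$ for $r\sim t$, and like $r^{-1}$ near $\scri$. These are the rates in (H1) with any $\alpha<1$ and $\mu=2$. For the persistence of these bounds under $Z$, and for the null structure (H2), this application relies on the precise form of the theorem of \cite{Hintz} as a black box. Our proofs use only (H1)--(H3).
\end{remark}

\begin{remark}
Whether $Q$ vanishes depends only on the initial data. For a stationary end, $Q$ is a quadratic expression in the mass, dipole and quadrupole moments \cite{NP}, and it is nonzero for a general quadrupole moment. Nonzero constants are also found numerically for pulses of radiation falling on a black hole \cite{FGS}. A $t^{-6}$ tail for such data is consistent with Theorem \ref{thm1}.

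Suppose that another tetrad converges to the principal one in a spatially compact region, with $\Psi_1,\Psi_3=O(t^{-3-\epsilon})$. Then $\Psi_0=\Phi_2+o(t^{-6})$ in that tetrad. So Theorem \ref{thm1} yields a tail of the form postulated in \cite{Gurriaran}, and identifies its coefficients. They all vanish for the data of Corollary \ref{coro}.
\end{remark}

\begin{remark}
The term $(\partial_tF_{s,2})S_s[Y_s]$ is the linear profile found in \cite{Millet}. We do not prove that $Y_s\neq0$ for generic nonlinear data. Our statements concern the curvature, and we do not construct a gauge in which the metric itself converges at these rates.
\end{remark}

\subsection{Method of proof}
In a tetrad chosen independently of the curvature, the Teukolsky equation has quadratic source terms involving all components of the perturbation. To improve their decay one would have to improve the gauge at each step. We avoid this by using the \emph{transverse} tetrad, in which $\Psi_1=\Psi_3=0$. Such tetrads are used for wave extraction in numerical relativity \cite{Nerozzi}, and exact wave equations for the Weyl scalars go back to \cite{SW}. In this tetrad each $\Phi_s$ solves a \emph{homogeneous} equation, whose coefficients converge to those of the Teukolsky operator. Any polynomial rate of convergence is then enough. There are four points to address.
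\begin{enumerate}
\item The smoothness of $\scri$ must be propagated, with polynomial bounds as $t\to\infty$.
\item The transverse tetrad exists only if the curvature perturbation is small compared with $M/r^3$. In the wave zone this is not given by (H1). We derive it from the Bianchi identities.
\item The decay of $\Phi_s$ must be improved until a tail appears. We alternate between the zero energy operator on Kerr, inverted in \cite{Millet}, and the Minkowski operator. This two-zone scheme and the use of Huygens' principle follow \cite{MTT,LO}; see also \cite{Hintz}.
\item The amplitude must be related to $Q$, which is defined in a different tetrad. We show that the two candidate integrands differ by a divergence on the sphere and by terms which tend to zero.
\end{enumerate}
Hypothesis (H1) controls all derivatives, so we can afford to lose derivatives at every step. In particular no high frequency estimate is needed.

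\subsection{Outline of the paper}
\begin{itemize}
\item Sections \ref{secGeom} and \ref{secAnal} fix the notation and the function spaces.
\item Section \ref{secScri} constructs Bondi coordinates and proves uniform smoothness at $\scri$.
\item Section \ref{secModel} treats the two model problems.
\item Section \ref{secFrame} constructs the transverse tetrad and derives the equation for $\Phi_s$.
\item Section \ref{secExp} gives the expansion. Section \ref{secAmp} computes its amplitudes and concludes.
\end{itemize}

\section{Geometric framework}\label{secGeom}
We use the signature $(+,-,-,-)$ and the GHP formalism \cite{GHP}, in the conventions of \cite[Section 4.12]{PR}. The vector $m$ of a null tetrad $(l,n,m)$ is defined only up to a phase, and all constructions are equivariant under this change. Thus $\Psi_k$ is a function of spin weight $2-k$.

Let $q$ be the round metric, and let $\eth,\ebar$ be the GHP operators on the unit sphere with $m_0=2^{-1/2}(\partial_\theta+\frac i{\sin\theta}\partial_\varphi)$. Let $\Lambda$ act on $\Y_{s,\ell}$ as $\ell(\ell+1)$. In spin weight $s$ we have $2\eth\ebar=s(s-1)-\Lambda$ and $2\ebar\eth=s(s+1)-\Lambda$. Throughout,
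\[
x=\frac1r,\qquad v=\frac tr,\qquad \vartheta=\frac v{1+v}.
\]

\subsection{The Teukolsky operator}
Put $\Delta=r^2-2Mr+a^2$ and $\zeta=r-ia\cos\theta$. In Boyer--Lindquist coordinates, with time $t'$, the principal tetrad $\mathbf e_K$ is
\[
l=\frac{(r^2+a^2)\partial_{t'}+\Delta\partial_r+a\partial_\varphi}{r^2},\quad
n=\frac{r^2\big((r^2+a^2)\partial_{t'}-\Delta\partial_r+a\partial_\varphi\big)}{2\Delta|\zeta|^2},\quad
m=\frac{ia\sin\theta\,\partial_{t'}+\sqrt2\,m_0}{\sqrt2\,\bar\zeta}.
\]
It is smooth across the future horizon, and its only nonzero Weyl scalar is $\Psi_2^K=-M\zeta^{-3}$. For any metric and tetrad, let
\begin{equation}\label{defO}
\mathcal O=(\tho-4\rho-\bar\rho)(\tho'-\rho')-(\eth_g-4\tau-\bar\tau')(\eth_g'-\tau')-3\Psi_2,
\end{equation}
where $\eth_g,\eth_g'$ are the angular GHP operators of the tetrad. The Teukolsky operators $T_2$ and $T_{-2}$ are $-2r^2\mathcal O$ and its primed version $-2r^2\mathcal O'$, computed for $(g_K,\mathbf e_K)$.

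We denote by $T_s^\flat$ the same operators for the Minkowski metric $\dd t^2+2\dd t\,\dd r-r^2q$ with the tetrad $(\partial_r,\partial_t-\frac12\partial_r,r^{-1}m_0)$. Explicitly, $T^\flat_s=r^{-3-s}P_sr^{3+s}$, where
\begin{equation}\label{defP}
B_s=2\partial_t+x^2\partial_x+2sx,\qquad
P_s=\partial_xB_s+s(s-1)-\Lambda=B_{s+1}\partial_x+s(s+1)-\Lambda .
\end{equation}
In terms of $\phi_s=r^{3+s}\Psi_{2-s}$, the Bianchi equations on Minkowski space read
\begin{equation}\label{flatBianchi}
\partial_x\phi_{s-1}+\ebar\phi_s=0,\qquad B_s\phi_s-2\eth\phi_{s-1}=0,\qquad s=-1,0,1,2.
\end{equation}
Let $\mathcal D^k$ be the operators of order at most $k$ in $r\partial_t,r\partial_r,\eth,\ebar$ whose coefficients are bounded with all their $Z$ derivatives. Then
\begin{equation}\label{KerrFlat}
T_s\in\mathcal D^2,\qquad T_s-T_s^\flat\in r^{-1}\mathcal D^2 .
\end{equation}
We write $T_s(0)$ and $T^\flat_s(0)$ for the operators obtained by setting $\partial_t=0$.

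\subsection{Bondi coordinates and the Newman--Penrose constants}
The coordinates $(t,r,\omega)$ are Bondi coordinates if
\begin{equation}\label{Bondi}
g=e^{2\beta}\Big(\frac Vr\dd t^2+2\dd t\,\dd r\Big)-r^2\hh_{AB}(\dd\omega^A-U^A\dd t)(\dd\omega^B-U^B\dd t),\qquad\det\hh=\det q.
\end{equation}
The Bondi tetrad is $l=e^{-2\beta}\partial_r$, $n=\partial_t-\frac V{2r}\partial_r+U^A\partial_A$, $m=r^{-1}(q^{-1}\hh)^{-1/2}m_0$.

Suppose that $g$ is Ricci flat, and that $\hh-q$, $\beta$, $rU$ and $V/r-1$ are smooth in $x$ and vanish at $x=0$. We recall some classical facts \cite{Sachs,NU,NP}. The curvature peels,
\[
\Psi_k=x^{5-k}(\Psi_k^0+x\Psi_k^1+\dots),
\]
and the shear is $\sigma^0x^2+\dots$, where $\sigma^0$ is a multiple of $\partial_x\hh(m_0,m_0)|_{x=0}$. With $N=\partial_t\bar\sigma^0$ and $0\leq k\leq 3$,
\begin{gather}
\Psi_{k+1}^1=-\ebar\Psi_k^0,\label{radial}\\
\partial_t\Psi_k^0=\eth\Psi_{k+1}^0+(3-k)\sigma^0\Psi_{k+2}^0,\qquad \Psi_3^0=-\eth N,\qquad\Psi_4^0=-\partial_tN,\label{evol}\\
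\partial_t\Psi_0^1=-\ebar\big(\eth\Psi_0^0+4\sigma^0\Psi_1^0\big).\label{NPlaw}
\end{gather}
These identities are often stated with an affine parameter and a parallel tetrad. That changes the $\Psi_k$ only at relative order $x^2$. Let $\Pi$ be the projection onto $\Y_{2,2}$. There are no harmonics of spin weight $3$ and degree $2$, so $\Pi\ebar=0$. By \eqref{NPlaw},
\begin{equation}\label{defQ}
Q=\Pi\Psi_0^1
\end{equation}
is independent of $t$. Its components are the Newman--Penrose constants.

\section{Analytic framework}\label{secAnal}
After decreasing the exponents in (H1) and (H2), we may assume that
\[
1<2\alpha<\mu\leq2,\qquad 0<\nu<\alpha,\qquad\nu\notin\mathbb Q.
\]
We set $\delta=2\alpha-1$, so that $0<\delta<\alpha<1$. The theorems will hold with any smaller positive value of $\delta$. From now on $f=O(w)$ means $|Zf|\lesssim w$ for every $Z$. Note that $1+v\lesssim t$ on $\mathcal M$.

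At $\scri=\{v=0\}$ we need smoothness in $v$. Let $\hat Z$ denote any product of $t\partial_t+r\partial_r$, of $(1+v)\partial_v$ at fixed $t$, and of angular derivatives. Where $v\gtrsim1$, these give the same bounds as the $Z$.

\begin{definition}
A spin weighted function $f$, defined for large $t$, belongs to $\A^{\gamma,\eta}$ if
\[
|\hat Zf|\lesssim t^{-\gamma+\epsilon}(1+v)^\eta\qquad\text{for all $\hat Z$ and all $\epsilon>0$.}
\]
It is \emph{tempered} if it belongs to some $\A^{\gamma,0}$. We write $\A^\gamma$ for the analogous space on $\scri$. For spin weight $s$ we put $\W_s^{\gamma,\eta}=\vartheta^{3+s}\A^{\gamma,\eta}$.

We write $f=\Oi(w)$ if, for every $Z$ and $\epsilon>0$, there is $\theta>0$ such that $|Zf|\lesssim t^\epsilon w$ on $\{v\geq t^{-\theta}\}$.
\end{definition}

In $\Oi$ bounds, all powers of $v$ may be ignored where $v\leq1$. Since $\partial_x=t\partial_v$, we have
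\begin{gather}
\Psi\in\W_s^{\gamma,\eta}\iff r^{3+s}\Psi\in\A^{\gamma-3-s,\eta-3-s},\label{conv}\\
\partial_x:\A^{\gamma,\eta}\to\A^{\gamma-1,\eta-1},\qquad B_s:\A^{\gamma,\eta}\to\A^{\gamma+1,\eta+1},\qquad P_s:\A^{\gamma,\eta}\to\A^{\gamma,\eta}.\label{mapping}
\end{gather}
The next lemma spares us from tracking the structure of error terms at $\scri$.

\begin{lemma}\label{interp}
Let $f$ be tempered. Suppose that for each $\epsilon>0$ there is $\theta>0$ such that $|f|\lesssim t^{-\gamma+\epsilon}(1+v)^\eta$ on $\{v\geq t^{-\theta}\}$. Then $f\in\A^{\gamma,\eta}$.
\end{lemma}
\begin{proof}
There is $A$ such that $|\hat Zf|\lesssim t^A$ for every $\hat Z$. Fix $\epsilon$ and the corresponding $\theta$. At fixed $(t,\omega)$, apply Lagrange interpolation in $v$ at $k$ equally spaced points of $[t^{-\theta},2t^{-\theta}]$. This gives $|f|\leq C_k(t^{-\gamma+\epsilon}+t^{A-k\theta})$ for $0\leq v\leq t^{-\theta}$. Taking $k$ large, we get the undifferentiated bound everywhere.

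On unit boxes in the variables $(\log t,\log(1+v),\omega)$ the weights are comparable to constants. The inequality $\|f\|_{C^j}\lesssim\|f\|_{C^0}^{1-j/k}\|f\|_{C^k}^{j/k}$, with $k$ large, then gives the bounds on derivatives.
\end{proof}

\section{Uniform smoothness of null infinity}\label{secScri}
\subsection{Construction of Bondi coordinates}
Put $\ee=t^{-\alpha}v^\nu$.

\begin{prop}\label{propBondi}
For small $v_0$ there are Bondi coordinates $(u,R,\Theta)$ on $\{u\geq2,\ v\leq2v_0\}$ such that the map $(\log t,\log r,\omega)\mapsto(\log u,\log R,\Theta)$ differs from the identity by $O(\ee)$. Moreover $\beta$, $\hh-q$, $v(V/R-1)$ and $uU$ are $O(\ee)$.
\end{prop}
\begin{proof}
Let $y=\log t$ and $\lambda=\log r$. By (H1) and (H2),
\begin{equation}\label{invmetric}
tr\,g^{-1}=2\partial_y\partial_\lambda-v(\partial_\lambda^2+q^{-1})+O(\ee)
\end{equation}
in the frame $\partial_y,\partial_\lambda,\partial_\omega$. Hypothesis (H2) is used for the coefficient of $\partial_y^2$, which is $v^{-1}g^{-1}(\dd t,\dd t)$.

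For covectors $p$ near $\dd y$, the null condition can be solved in the form $p_\lambda+H(\lambda,y,\omega,p_y,p_\omega)=0$. The function $H$ is homogeneous of degree one in $(p_y,p_\omega)$, and $H=H_0+O(\ee)$ with $H_0=O(v|p_\omega|^2)$. The null geodesics are the Hamiltonian trajectories of $H$, with time $\lambda$. The Hamiltonian vector field and all its derivatives are $O(v^\nu)=O(e^{-\nu(\lambda-y)})$, which is integrable in $\lambda$.

Hence, for each $(y_\infty,\omega_\infty)$, there is a unique trajectory with $(y,\omega,p_y,p_\omega)\to(y_\infty,\omega_\infty,1,0)$ as $\lambda\to\infty$. For $H_0$ this trajectory is constant. By Gr\"onwall's lemma, applied also to the differentiated equations, the trajectory of $H$ differs from a constant by $O(\ee)$. For small $v_0$ we can therefore regard $u=e^{y_\infty}$ and $\Theta=\omega_\infty$ as functions on spacetime.

By homogeneity the flow preserves the form $p_y\dd y+p_\omega\dd\omega$. This form tends to $\dd y_\infty$, so $\dd y_\infty=p$. Thus $u$ is an optical function, and $\Theta$ is constant along its generators.

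On a level set of $(u,r)$, the vectors $\partial_{\Theta^A}$ differ from $\partial_{\omega^A}$ by $O(\ee)\partial_\omega+O(\ee)t\partial_t$. The induced metric is therefore $-r^2(q+O(\ee))$. Define $R$ by requiring its determinant to be $R^4\det q$. Then $R=r(1+O(\ee))$, $\hh=q+O(\ee)$, and $g$ has the form \eqref{Bondi}.

Finally, the form \eqref{invmetric} is preserved by our change of variables. The remaining bounds follow from $g^{uR}=e^{-2\beta}$, $g^{RR}=-e^{-2\beta}V/R$ and $g^{RA}=e^{-2\beta}U^A$.
\end{proof}

We interpolate between the two systems of logarithmic coordinates with a cutoff in $v_0\leq v\leq2v_0$. For small $v_0$ this yields a global coordinate system, which we again call $(t,r,\omega)$. It is a Bondi system for $v\leq v_0$. By (H1) and Proposition \ref{propBondi},
\begin{equation}\label{metricInt}
g-g_K=\Oi(\varpi),\qquad \varpi=t^{-\alpha}(1+v)^{\alpha-\mu}.
\end{equation}

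We also fix a reference tetrad $\mathbf e$ for $g$ and large $t$. For $v\geq v_0$ it is $(g_K^{-1}g)^{-1/2}\mathbf e_K$, and for $v\leq v_0/2$ it is the Bondi tetrad. In between, these two differ by a Lorentz transformation $1+O(t^{-\alpha})$, whose logarithm we cut off. Then
\begin{equation}\label{tetradInt}
\mathbf e-\mathbf e_K=\Oi(\varpi).
\end{equation}
Unless stated otherwise, $\Psi_k$ now denotes the Weyl scalars of $g$ in the tetrad $\mathbf e$.

\subsection{Propagation of smoothness}
\begin{lemma}\label{cone}
On the cone $t=2$, the tensor $\hh$ is smooth in $x$ up to $x=0$. The coefficient of $x^2$ in its Taylor series is pure trace.
\end{lemma}
\begin{proof}
Since $\beta\to0$, the affine parameter of the generators is comparable to $r$. By (H3), the generators end on the smooth boundary of a completion $\hat g=\Omega^2g$. They cross this boundary transversally, because it is null. So they form a smooth family up to $\Omega=0$, and $\Omega r$ is bounded above and below.

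The function $(\Omega r)^4=\det(\hat g_{AB})/\det q$ is smooth and positive. Hence $x$ is a smooth boundary defining function on the cone, and $\hh_{AB}=-(\Omega r)^{-2}\hat g_{AB}$ is smooth. By the equation for the shear, the trace free part of the $x^2$ coefficient is a nonzero multiple of $\lim r^4\Psi_0$. This limit vanishes by the peeling theorem \cite{Penrose}.
\end{proof}

\begin{prop}\label{propSmooth}
Let $\U=rU$ and $b=V/r-1$. On $\{t\geq2,\ v\leq v_0\}$, the quantities $\hh-q,\beta,\U,b$ are smooth up to $v=0$ and vanish there. They are bounded by $t^{-\nu/2}$ together with all their $\hat Z$ derivatives. The functions $r^{5-k}\Psi_k$ are tempered.
\end{prop}
\begin{proof}
For noninteger $k>0$, let $\E^k$ be the space of tensors
\[
\sum_{1\leq j<k}f_j(t,\omega)v^j+f',\qquad f_j=O(t^{-\nu/2}),\quad f'=O(t^{-\nu/2}v^k).
\]
It is stable under $Z$ and under composition with smooth functions vanishing at $0$. For $k\geq\nu$, a product of two of its elements lies in $\E^{k+\nu}$ and has no term in $v^1$.

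Put $D=r\partial_r=-v\partial_v$. The main vacuum equations for \eqref{Bondi}, see \cite{Sachs,MW}, have the form
\begin{align}
D\beta&=\tfrac1{16}|D\hh|_{\hh}^2,\label{B1}\\
(D+2)\big[e^{-2\beta}\hh\,(D-1)\U\big]&=G_1(\hh,\beta),\label{B2}\\
(D+1)b&=G_2(\hh,\beta,\U),\label{B3}\\
(D+1)(t\partial_t\hh)&=v\,G_3(\hh,\beta,\U,b)+\tfrac12\hh\,\mathrm{tr}\big(\hh^{-1}(D\hh)\hh^{-1}(t\partial_t\hh)\big).\label{B4}
\end{align}
The $G_i$ are smooth functions of their arguments and of their $D$ and angular derivatives of order at most two. They vanish at the Minkowski values. We need three classical facts about the first Taylor coefficients of these equations \cite{Sachs,CMS}. Write $\hh=q+xC+x^2C'+\dots$, and let $\hat C'$ be the trace free part of $C'$.
\begin{enumerate}[label=(\alph*)]
\item Given \eqref{B1} and \eqref{B2}, the coefficient of $x$ in $G_2$ vanishes.
\item Given \eqref{B1}, the coefficient of $x^2$ in $G_1$ is a multiple of $\operatorname{div}\hat C'$.
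\item Given \eqref{B1}--\eqref{B3} to order $x$, the coefficient of $x^2$ in \eqref{B4} yields $\partial_t\hat C'=0$.
\end{enumerate}

Consider an equation $(D+j)f=G$ with $G\in\E^k$. Suppose that $j\geq1$, that $G$ has no term in $v^j$, and that $f=O(t^{-\nu/2})$ on $v=v_0$. Integration from $v=v_0$ then gives $f\in\E^k$. If $j\in\{0,-1\}$ and $v^{-j}f\to0$ as $v\to0$, integration from $v=0$ gives the same conclusion. All these boundary conditions are supplied by Proposition \ref{propBondi}.

We prove by induction that $\hh-q\in\E^k$ for $k\in\{\nu,2\nu,3\nu,\dots\}$. The case $k=\nu$ is Proposition \ref{propBondi}. Assume the claim for $k$, and solve \eqref{B1}, \eqref{B2}, \eqref{B3} in this order. We obtain $\beta,\U,b\in\E^k$, provided the resonant terms are absent. The resonant term of \eqref{B3} vanishes by (a). That of \eqref{B2} occurs only for $k>2$. In that case we first solve the equations in $\E^{3/2}$. Then $\hat C'=0$ by (c) and Lemma \ref{cone}, and the term vanishes by (b).

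The right side of \eqref{B4} now lies in $\E^{k+\nu}$ and has no term in $v^1$. Hence $t\partial_t\hh\in\E^{k+\nu}$. We integrate in $t$ at fixed $r$, starting from $t=2$. For $j\geq\nu$,
\[
\int_2^tt'^{-\nu/2}(t'/r)^j\,\frac{\dd t'}{t'}\lesssim t^{-\nu/2}v^j .
\]
Apply this to the Taylor terms and to the remainder; the derivatives $D$ and $\partial_\omega$ commute with the integration. The initial value $\hh(2,\cdot)-q$ lies in every $\E^k$, by Lemma \ref{cone} and $x=t^{-1}v$. Thus $\hh-q\in\E^{k+\nu}$. This closes the induction and proves the first assertions.

In the coordinates $(y=\log t,v,\omega)$,
\[
x^2g=e^{2\beta}\big((1+b)v^2\dd y^2-2\dd y(\dd v-v\,\dd y)\big)-\hh_{AB}(\dd\omega^A-v\U^A\dd y)(\dd\omega^B-v\U^B\dd y).
\]
This metric, its inverse, and the tetrad $(\frac{r^2}tl,\,tn,\,rm)$ are bounded with all derivatives. The Weyl scalars of $x^2g$ in this tetrad are $r^2v^{k-2}\Psi_k$. They vanish at $v=0$ by peeling. Dividing by $v$, we see that $r^{5-k}\Psi_k$ is tempered near $\scri$. Elsewhere this follows from \eqref{metricInt}.
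\end{proof}

In particular $Q$ is defined and conserved for $t\geq2$, and $N=O(t^{-\nu/2})$.

\section{The model problems}\label{secModel}
In this section $s=\pm2$.

\subsection{The Kerr operator at zero energy}
Up to a bounded, smooth, invertible factor on the left, $T_s$ is the operator of \cite{Millet} acting on $r^{2+s}(\zeta/r)^{2-s}\Psi$. Let $\overline H^{k,\lambda}_{(b)}=x^{\lambda+3/2}\overline H^k_b$ be the weighted b-Sobolev spaces used there. Assume $k>\frac12+s$ and $-\frac32-s-|s|<\lambda<-\frac12-s+|s|$. Millet proves in \cite[Section 6.6]{Millet} that his zero energy operator is Fredholm onto $\overline H^{k-1,\lambda}_{(b)}$ from its natural domain in $\overline H^{k,\lambda}_{(b)}$. His computation of the kernel and cokernel, in the same section, shows that both are trivial for these weights. For $\Psi$ the weights correspond to $r^{-\eta}$ with $0<\eta<5$. With Sobolev embedding we obtain the following.

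\begin{prop}[Millet]\label{zero}
Let $0<\eta<\eta'<5$. If $f=O(r^{-\eta'})$ on $\{r\geq r_0\}$, then $T_s(0)\Psi=f$ has a unique solution $\Psi=O(r^{-\eta})$. The quantity $\sup r^\eta|\Psi|$ is bounded by finitely many of the seminorms $\sup r^{\eta'}|Zf|$.
\end{prop}

For $Y\in\Y_{s,2}$ we have $T_s^\flat(0)Y=0$, so $T_s(0)Y=O(r^{-1})$. This defines the stationary solution
\begin{equation}\label{defS}
S_s[Y]=Y-T_s(0)^{-1}T_s(0)Y=Y+O(r^{-1+\epsilon}).
\end{equation}

\subsection{The Minkowski operator}
We use the conformal inversion, which turns late time asymptotics into a Taylor expansion at the vertex of a cone. Let $\mathcal C=\{(X_0,X)\in\mathbb R^{1+3}:\ X_0<0,\ |X|\leq|X_0|\}$.

\begin{lemma}\label{vertex}
Let $m\in\mathbb R\setminus\mathbb Z$ and $0\leq\eta<2$. Let $f$ be smooth on $\mathcal C$ and vanish for $X_0\leq-1$. Assume that
\[
|\Box f|\lesssim|X_0|^{m-2}\Big(\frac{|X_0|}{|X|}\Big)^\eta,\qquad\text{and}\qquad|\partial^J\Box f|\lesssim|X_0|^{m-2-|J|}\ \text{ for all $J$ where } |X|\geq\tfrac12|X_0| .
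\]
Then there is a polynomial $p$ of degree less than $m$ such that $|f-p|\lesssim|X_0|^m$. If $m<0$, then $p=0$.
\end{lemma}
\begin{proof}
Using a dyadic partition in $X_0$, write $\Box f=\sum_{k\geq0}G_k$, with $G_k$ supported in $2^{-k-1}\leq|X_0|\leq2^{-k+1}$. The set $\mathcal C$ contains the past of each of its points. Hence $f=\sum f_k$, where
\[
f_k(X_0,X)=\frac1{4\pi}\int\frac{G_k(X_0-|X'|,X+X')}{|X'|}\,\dd X' .
\]
We have $f_k=0$ for $|X_0|>2^{-k+1}$. Since $\eta<2$, the integrals $\int_{|X'|\leq2}|X'|^{-1}|X+X'|^{-\eta}\dd X'$ are uniformly bounded. By scaling, $|f_k|\lesssim2^{-km}$. For $m<0$ we conclude by summation.

Let $m>0$, and suppose $|X_0|\leq2^{-k}/100$. On the support of the integrand,
\[
|X+X'|\geq\big|X_0-|X'|\big|-2|X_0|\geq\tfrac12\big|X_0-|X'|\big| .
\]
So only the region where $G_k$ has controlled derivatives contributes; this is Huygens' principle. Differentiating under the integral, we see that $f_k$ is smooth up to the vertex on this convex set, with $|\partial^Jf_k|\lesssim2^{-k(m-|J|)}$.

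Let $p_k$ be the Taylor polynomial of $f_k$ at the vertex, of degree $d=\lfloor m\rfloor$. The series $p=\sum p_k$ converges. At a point with $2^{-j-1}<|X_0|\leq2^{-j}$,
\[
|f-p|\lesssim\sum_{k\leq j-7}2^{-k(m-d-1)}2^{-j(d+1)}+\sum_{j-7<k\leq j+2}2^{-km}+\sum_{k>j-7}\sum_{i\leq d}2^{-k(m-i)}2^{-ji}\lesssim2^{-jm}.\qedhere
\]
\end{proof}

The functions $\phi_{j,\ell}=r^{3+j}F_{j,\ell}=t^{-\ell-1+j}(2+v)^{-\ell-1-j}$ satisfy
\begin{equation}\label{ladder}
\partial_x\phi_{j,\ell}=-(\ell+1+j)\phi_{j+1,\ell},\qquad B_j\phi_{j,\ell}=-(\ell+1-j)\phi_{j-1,\ell}.
\end{equation}
Therefore $T_s^\flat(F_{s,\ell}Y)=0$ for $Y\in\Y_{s,\ell}$. We define the \emph{profiles} of order $6$ and $7$ to be the solutions
\[
F_{s,2}Y\quad\text{and}\quad(\partial_tF_{s,2})Y+F_{s,3}Y',\qquad Y\in\Y_{s,2},\ Y'\in\Y_{s,3},
\]
respectively. A profile of order $n$ lies in $\W_s^{n,0}$. Unless it vanishes, it lies in no $\W_s^{\gamma,\eta}$ with $\gamma>n$.

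\begin{prop}\label{flat}
Let $\gamma<8$ and $0<\eta<2$. Suppose that $r^{3+s}\Psi$ is tempered and that $T_s^\flat\Psi\in\W_s^{\gamma,\eta}$. Suppose also that $\Psi=O(t^{-\gamma+\eta+\epsilon})$ on $\{r\leq2r_0\}$ for all $\epsilon>0$. Then, modulo $\W_s^{\gamma,2}$, the function $\Psi$ is a sum of profiles of order less than $\gamma$.
\end{prop}
\begin{proof}
Multiply $\Psi$ by cutoffs vanishing near $r=r_0$ and for bounded $t$, and extend it by zero to $r\geq0$, $t>0$. This changes $\Psi$ and $T^\flat_s\Psi$ by elements of $\W_s^{\gamma,\eta}$. Let $\phi=r^{3+s}\Psi$.

We first reduce to the scalar wave equation. Set
\[
(A,A')=(B_1B_2,\ \partial_x^2)\ \text{ if } s=2,\qquad (A,A')=(\partial_x^2,\ B_{-1}B_0)\ \text{ if } s=-2 .
\]
By \eqref{defP}, $\partial_xP_j=P_{j+1}\partial_x$ and $B_jP_j=P_{j-1}B_j$, where $\Lambda$ always acts in spin weight $s$. It follows that
\begin{equation}\label{TS}
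P_0A=AP_s,\qquad A'A=(P_s+\Lambda)(P_s+\Lambda-2).
\end{equation}
The operator $\ebar^2$ (if $s=2$) or $\eth^2$ (if $s=-2$) commutes with $\Lambda$. It identifies smooth functions of spin weight $s$ with smooth scalar functions having no harmonics of degree $\leq1$. We use it to regard $\phi_0=A\phi$ as a scalar. By \eqref{conv} and \eqref{mapping}, $P_0\phi_0\in\A^{\gamma-3,\eta-3}$.

On Minkowski space, $\Box(\phi_0/r)=-r^{-3}P_0\phi_0$. The conformal inversion
\[
X_0=-\frac{1+v}{t(2+v)},\qquad X=\frac{\omega}{t(2+v)}
\]
maps $\{t>0\}\cup\scri$ onto $\mathcal C$, with $|X_0|\sim t^{-1}$ and $|X_0|/|X|=1+v$. By conformal covariance, $f=t(2+v)\phi_0$ satisfies
\[
\Box_Xf=-\big(t(2+v)\big)^3P_0\phi_0\in\A^{\gamma-6,\eta}.
\]
Lemma \ref{vertex} applies with $m=\gamma-4-\epsilon$, for all small $\epsilon>0$. The polynomial $p$ does not depend on $\epsilon$. It has degree less than $\gamma-4<4$ and, like $f$, it has no harmonics of degree $\leq1$. So it is a combination of
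\[
|X|^2Y,\qquad X_0|X|^2Y,\qquad|X|^3Y',\qquad Y\in\Y_{0,2},\ Y'\in\Y_{0,3}.
\]
After division by $t(2+v)$, these become multiples of $\phi_{0,2}Y$, $(\partial_t\phi_{0,2})Y$ and $\phi_{0,3}Y'$. By Lemma \ref{interp}, $\phi_0$ equals the corresponding combination modulo $\A^{\gamma-3,-1}$ in $r\geq r_0$.

Finally, \eqref{TS} gives
\[
\Lambda(\Lambda-2)\phi=A'\phi_0-(P_s+2\Lambda-2)P_s\phi,
\]
and $\Lambda(\Lambda-2)$ is invertible in spin weight $\pm2$. By \eqref{ladder}, $A'$ maps the three explicit terms to $r^{3+s}$ times profiles of orders $6$, $7$ and $7$. By \eqref{mapping}, the other terms lie in $\A^{\gamma-3-s,-1-s}=r^{3+s}\W_s^{\gamma,2}$.
\end{proof}

\section{The transverse tetrad}\label{secFrame}
\subsection{A first improvement for the curvature}
Let $\check\Psi_k=\Psi_k$ for $k\neq2$, and $\check\Psi_2=\Psi_2-\Psi_2^K$. By \eqref{metricInt} and \eqref{tetradInt}, $\check\Psi_k=\Oi(r^{-2}\varpi)$. Where $r\sim t$, this bound is larger than $\Psi_2^K$, so it has to be improved.

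\begin{prop}\label{curv}
For $-2\leq s\leq2$ we have $\check\Psi_{2-s}\in\W_s^{3+\delta,2}$.
\end{prop}
\begin{proof}
Put $\gamma=2+2\alpha=3+\delta$ and $\eta=2+2\alpha-\mu\in(0,2)$. Write the Bianchi equations for $(g,\mathbf e)$, multiplied by $r$, as $\mathcal B_g\Psi=0$. Define $\mathcal B_K$ and $\mathcal B^\flat$ similarly. These are first order operators in $r\partial_t,r\partial_r,\eth,\ebar$. The coefficients of $\mathcal B_g-\mathcal B_K$ are $\Oi(\varpi)$, and those of $\mathcal B_K-\mathcal B^\flat$ are $O(r^{-1})$. Hence
\[
\mathcal B^\flat\check\Psi=(\mathcal B^\flat-\mathcal B_g)\check\Psi+(\mathcal B_K-\mathcal B_g)\Psi^K=\Oi\big(r^{-3}\varpi+r^{-2}\varpi^2\big)=\Oi\big(t^{-\gamma}(1+v)^\eta\big).
\]
In the last step we used $t^{\alpha-1}\lesssim(1+v)^{\alpha-1}$.

The functions $\phi_s=r^{3+s}\check\Psi_{2-s}$ are tempered by Proposition \ref{propSmooth}. By \eqref{flatBianchi} and Lemma \ref{interp},
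\[
I_s:=\partial_x\phi_{s-1}+\ebar\phi_s\in\A^{\gamma-3-s,\eta-3-s},\qquad
J_s:=B_s\phi_s-2\eth\phi_{s-1}\in\A^{\gamma-2-s,\eta-2-s}.
\]
We have $P_2\phi_2=\partial_xJ_2+2\eth I_2$ and $P_{-2}\phi_{-2}=B_{-1}I_{-1}-\ebar J_{-1}$. Therefore $T_s^\flat\check\Psi_{2-s}\in\W_s^{\gamma,\eta}$ for $s=\pm2$. For bounded $r$, we have $\check\Psi_k=O(t^{-\mu})=O(t^{-\gamma+\eta})$. Since $\gamma<6$, Proposition \ref{flat} proves the claim for $s=\pm2$.

For $s=2,1,0$ in turn, suppose that $\phi_s\in\A^{\gamma-3-s,-1-s}$. Integrate $t\partial_v\phi_{s-1}=I_s-\ebar\phi_s$ from $r=r_0$ at fixed $t$. This gives
\[
|\phi_{s-1}|\lesssim t^{-\mu}+t^{-\gamma+2+s+\epsilon}\int_v^{t/r_0}(1+v')^{-1-s}\dd v'\lesssim t^{-\gamma+2+s+2\epsilon}(1+v)^{-s},
\]
because $\mu>\gamma-2$ and $1+v\lesssim t$. By Lemma \ref{interp} and \eqref{conv}, this is the claim for $s-1$.
\end{proof}

\subsection{The exact Teukolsky equation}
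Let $(o,\iota)$ be a local spin frame for $\mathbf e$, and let $\Psi(\cdot,\cdot,\cdot,\cdot)$ be the Weyl spinor. We look for a new spin frame
\[
o'=\frac{o+z\iota}{\sqrt{1-zw}},\qquad\iota'=\frac{\iota+wo}{\sqrt{1-zw}},\qquad\text{with}\quad\Psi(o',o',o',\iota')=\Psi(o',\iota',\iota',\iota')=0 .
\]
The first condition reads
\begin{equation}\label{transverse}
(\Psi_1+3z\Psi_2+3z^2\Psi_3+z^3\Psi_4)+w(\Psi_0+3z\Psi_1+3z^2\Psi_2+z^3\Psi_3)=0 .
\end{equation}
The second is obtained by exchanging $z\leftrightarrow w$ and $\Psi_k\leftrightarrow\Psi_{4-k}$. Both are unchanged if we replace $\Psi_k,z,w$ by
\[
\psi_k=r^3\vartheta^{k-2}\Psi_k,\qquad\tilde z=z/\vartheta,\qquad\tilde w=\vartheta w .
\]
By Proposition \ref{curv}, $\psi_k\in\A^{\delta,0}$ for $k\neq2$, and $\psi_2+M(r/\zeta)^3\in\A^{\delta,0}$. At a point where only $\psi_2$ is nonzero, the Jacobian of the system at $\tilde z=\tilde w=0$ is $3\psi_2$ times the identity. So for large $t$ there is a unique small solution, which is a holomorphic function of the ratios $\psi_k/\psi_2$. It satisfies
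\begin{equation}\label{zw}
\tilde z,\tilde w\in\A^{\delta,0},\qquad|\tilde w|\lesssim|\psi_3|+|\psi_4| .
\end{equation}
The last bound holds because $\tilde w=0$ whenever $\psi_3=\psi_4=0$. This defines the transverse tetrad. Its extreme Weyl scalars are
\begin{equation}\label{defPhi}
\Phi_2=(1-zw)^{-2}\sum_k\binom4kz^k\Psi_k,\qquad\Phi_{-2}=(1-zw)^{-2}\sum_k\binom4kw^k\Psi_{4-k}.
\end{equation}
They lie in $r^{-3}\vartheta^{s}\A^{\delta,0}$, that is,
\begin{equation}\label{start}
\Phi_s\in\W_s^{3+\delta,3}.
\end{equation}

\begin{prop}\label{exact}
For $s=\pm2$ we have $T_s^g\Phi_s=0$. Here $T_s^g-T_s$ is an operator of order at most two in $r\partial_t,r\partial_r,\eth,\ebar$, with coefficients $\Oi(t^{-\delta})$.
\end{prop}
\begin{proof}
In this proof all GHP quantities refer to the transverse tetrad. When $\Psi_1=\Psi_3=0$, four of the Bianchi equations and one of the Ricci equations read
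\begin{gather*}
(\tho'-\rho')\Psi_0=3\sigma\Psi_2,\qquad(\eth'_g-\tau')\Psi_0=3\kappa\Psi_2,\\
(\tho-3\rho)\Psi_2=\sigma'\Psi_0,\qquad(\eth_g-3\tau)\Psi_2=\kappa'\Psi_0,\\
(\tho-\rho-\bar\rho)\sigma-(\eth_g-\tau-\bar\tau')\kappa=\Psi_0 .
\end{gather*}
The last three equations give
\[
(\tho-4\rho-\bar\rho)(\sigma\Psi_2)-(\eth_g-4\tau-\bar\tau')(\kappa\Psi_2)=\Psi_2\Psi_0+(\sigma\sigma'-\kappa\kappa')\Psi_0 .
\]
Inserting the first two, we obtain
\[
\big(\mathcal O-3(\sigma\sigma'-\kappa\kappa')\big)\Psi_0=0,
\]
with $\mathcal O$ as in \eqref{defO}. The primed equation holds for $\Psi_4$. Let $T_{\pm2}^g$ be these two operators multiplied by $-2r^2$.

By \eqref{metricInt}, \eqref{tetradInt} and \eqref{zw}, the metric and the transverse tetrad differ from $g_K$ and $\mathbf e_K$ by $\Oi(t^{-\delta})$. The spin coefficients then differ by $\Oi(r^{-1}t^{-\delta})$, and $\Psi_2$ differs by $\Oi(r^{-3}t^{-\delta})$. Since $\kappa,\kappa',\sigma,\sigma'$ vanish for $\mathbf e_K$, the claim follows.
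\end{proof}

\section{The late time expansion}\label{secExp}
\begin{lemma}\label{near}
Let $\Psi\in\W_s^{\gamma,\eta}$ with $0\leq\eta\leq3$. Suppose that $T_s^g\Psi=O(t^{-\gamma+\epsilon})$ in $\{r\leq t\}$ for all $\epsilon>0$. Then $\Psi\in\W_s^{\gamma,0}$.
\end{lemma}
\begin{proof}
Let $\chi(r/t)$ be a cutoff equal to $1$ for $r\leq t/2$ and to $0$ for $r\geq t$. We have
\[
T_s(0)(\chi\Psi)=\chi T_s^g\Psi+\chi(T_s-T_s^g)\Psi+\chi(T_s(0)-T_s)\Psi+[T_s(0),\chi]\Psi .
\]
In the second term we gain a factor $t^{-\delta}\lesssim v^{-\delta}$. Each term of $T_s(0)-T_s$ contains $r\partial_t=v^{-1}t\partial_t$, so in the third we gain $v^{-1}\leq v^{-\delta}$. The commutator is supported where $v\sim1$. So the right side is $O(t^{-\gamma+\epsilon}v^{\eta'})$, with $\eta'=\max(\eta-\delta,\epsilon)\in(0,5)$.

Apply Proposition \ref{zero} at each fixed $t$. It gives $|\chi\Psi|\lesssim t^{-\gamma+2\epsilon}v^{\eta'}$. By Lemma \ref{interp}, $\Psi\in\W_s^{\gamma,\max(\eta-\delta,0)}$. Finitely many repetitions prove the lemma.
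\end{proof}

\begin{lemma}\label{wave}
If $\Phi_s\in\W_s^{\gamma,0}$ with $\gamma\leq7$, then, modulo $\W_s^{\gamma+\delta,2}$, the function $\Phi_s$ is a sum of profiles of order less than $\gamma+\delta$.
\end{lemma}
\begin{proof}
We have $r^{-1}\lesssim t^{-\delta}(1+v)^\delta$. By \eqref{KerrFlat} and Proposition \ref{exact},
\[
T_s^\flat\Phi_s=(T_s^\flat-T_s^g)\Phi_s=\Oi\big(t^{-\gamma-\delta}(1+v)^\delta\big).
\]
Since $P_s(r^{3+s}\Phi_s)$ is tempered, Lemma \ref{interp} gives $T_s^\flat\Phi_s\in\W_s^{\gamma+\delta,\delta}$. Now apply Proposition \ref{flat} with the exponents $(\gamma+\delta,\delta)$.
\end{proof}

\begin{prop}\label{expansion}
There exists $\tilde Q_s\in\Y_{s,2}$ such that
\begin{equation}\label{exp6}
\Phi_s-F_{s,2}\tilde Q_s\in\W_s^{6+\delta,2},\qquad\Phi_s-F_{s,2}S_s[\tilde Q_s]=O(t^{-6-\delta+\epsilon}\vartheta^{3+s}).
\end{equation}
If $\tilde Q_s=0$, there exist $Y_s\in\Y_{s,2}$ and $Y_s'\in\Y_{s,3}$ such that
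\begin{equation}\label{exp7}
\Phi_s-(\partial_tF_{s,2})S_s[Y_s]-F_{s,3}Y_s'=O(t^{-7-\delta+\epsilon}\vartheta^{3+s}).
\end{equation}
\end{prop}
\begin{proof}
By \eqref{start} and Lemma \ref{near}, $\Phi_s\in\W_s^{3+\delta,0}$. There are no profiles of order less than $6$. So Lemmas \ref{wave} and \ref{near}, used alternately, give $\Phi_s\in\W_s^{6,0}$ after finitely many steps. One more use of Lemma \ref{wave} gives the first statement in \eqref{exp6}.

We next adapt the profiles to the black hole. Let $fY$ be one of the terms $F_{s,2}Y$, $(\partial_tF_{s,2})Y$ or $F_{s,3}Y$, and let $n$ be its order. Put $S=S_s[Y]$ in the first two cases and $S=Y$ in the third. In $r\leq t$ we write $f=ct^{-n}+f_1$ with $f_1=O(rt^{-n-1})$; in the third case $c=0$. We have $cT_s(0)S=cT_s^\flat(0)Y=0$ and $T_s^\flat(fY)=0$. Hence
\[
T_s(fS)=\big[T_s(0)(f_1S)-T_s^\flat(0)(f_1Y)\big]+\big[(T_s-T_s(0))(fS)-(T_s^\flat-T_s^\flat(0))(fY)\big].
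\]
Each of the four terms is $O(rt^{-n-1})$. By \eqref{KerrFlat} and \eqref{defS}, each bracket gains a further factor $r^{-1+\epsilon}$. With Proposition \ref{exact}, we conclude that
\begin{equation}\label{approx}
T_s^g(fS)=O(t^{-n-\delta+\epsilon})\qquad\text{in }r\leq t.
\end{equation}

Let $\chi(r/t)$ be a cutoff equal to $1$ for $r\leq t$ and to $0$ for $r\geq2t$. Then $\chi f(S-Y)\in\W_s^{n+\delta,2}$. Take $f=F_{s,2}$ and $Y=\tilde Q_s$. By \eqref{approx}, Lemma \ref{near} applies to $\Phi_s-fY-\chi f(S-Y)$ and places it in $\W_s^{6+\delta,0}$. Since $(1-\chi)f(S-Y)=O(t^{-n-1+\epsilon}\vartheta^{3+s})$, the second statement in \eqref{exp6} follows.

If $\tilde Q_s=0$, we have shown that $\Phi_s\in\W_s^{6+\delta,0}$. In all further uses of Lemma \ref{wave}, the profile of order $6$ must then vanish. So the iteration reaches $\Phi_s\in\W_s^{7,0}$, and the next step produces a profile of order $7$ modulo $\W_s^{7+\delta,2}$. The same use of \eqref{approx} and Lemma \ref{near} gives \eqref{exp7}.
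\end{proof}

\section{Computation of the amplitudes}\label{secAmp}
Let $\phi=r^5\Phi_2$. By \eqref{exp6}, on $\scri$,
\begin{equation}\label{onScri}
\phi\in\frac{\tilde Q_2}{32\,t}+\A^{1+\delta},\qquad\partial_x\phi\in-\frac5{64}\tilde Q_2+\A^{\delta},\qquad r\Phi_{-2}\in\frac{\tilde Q_{-2}}{2t^5}+\A^{5+\delta}.
\end{equation}

\subsection{The Newman--Penrose constants in a rotated tetrad}
For $j=0,1$ we introduce the polynomials $p_j(L)=\sum_k\binom4kL^k\Psi_k^j$, and we write $p_0'=\dd p_0/\dd L$. The following identity is exact.

\begin{lemma}\label{identity}
On a cone $t=\mathrm{const}$, let $z=xL+x^2L_1+\dots$ be of spin weight one and smooth in $x$. Put $\mathcal P=r^5\sum_k\binom4kz^k\Psi_k$. Then $\mathcal P|_{x=0}=p_0(L)$, and
\[
Q=\Pi\Big[\partial_x\mathcal P|_{x=0}-p_0'(L)L_1-\big(4p_0(L)-Lp_0'(L)\big)\ebar L\Big].
\]
\end{lemma}
\begin{proof}
Expanding in $x$, we find $\mathcal P=p_0(L)+x\big(p_1(L)+p_0'(L)L_1\big)+\dots$. The function $G=\sum_{k=1}^4\binom4kL^k\Psi_{k-1}^0$ has spin weight three. Its derivative with respect to $L$ is
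\[
4\sum_{k=0}^3\binom3kL^k\Psi_k^0=4p_0(L)-Lp_0'(L).
\]
By \eqref{radial},
\[
\ebar G=\Psi_0^1-p_1(L)+\big(4p_0(L)-Lp_0'(L)\big)\ebar L .
\]
We conclude by applying $\Pi$, which annihilates the left side.
\end{proof}

\begin{prop}\label{amp2}
We have $\tilde Q_2=-\frac{64}5Q$. If the spacetime in (H3) is a Kerr exterior, then $Q=0$.
\end{prop}
\begin{proof}
Apply Lemma \ref{identity} to the function $z$ of the transverse tetrad, and let $W=(xw)|_{x=0}$. By \eqref{zw},
\[
L\in\A^{\delta-1},\qquad L_1\in\A^{\delta-2},\qquad W\in\A^{\delta+1},\qquad zw\in\A^{2\delta,0}.
\]
We have $\mathcal P=(1-zw)^2\phi$. So \eqref{onScri} gives $p_0(L)\in\A^1$ and $\partial_x\mathcal P|_{x=0}\in-\frac5{64}\tilde Q_2+\A^\delta$.

The leading coefficient of \eqref{transverse} at $x=0$ is $p_0'(L)+W\big(4p_0(L)-Lp_0'(L)\big)=0$. Hence
\[
p_0'(L)=-\frac{4Wp_0(L)}{1-LW}\in\A^{2+\delta}.
\]
The last two terms in Lemma \ref{identity} therefore lie in $\A^\delta$. Since $Q$ is constant, letting $t\to\infty$ gives $Q=-\frac5{64}\tilde Q_2$.

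Now suppose that the cone $t=2$ lies in Kerr. By the proof of Lemma \ref{cone}, the tetrad $(r^2l,n,rm)$ is smooth on this cone up to the conformal boundary of Kerr. There $n$ is tangent to the generators of $\scri$. The outgoing principal null direction of Kerr is smooth up to $\scri$ and transverse to it. It is therefore represented by $o+z\iota$, with $z/x$ smooth up to $x=0$. This $z$ is a double root of $\sum\binom4kz^k\Psi_k$. So $\mathcal P=0$ and $p_0(L)=p_0'(L)=0$, and Lemma \ref{identity} gives $Q=0$.
\end{proof}

\subsection{The waveform}
\begin{prop}\label{amp4}
Let $n\in\{5,6\}$, and suppose that $r\Phi_{-2}|_{\scri}\in\A^n$. Then $N\in\A^{n-1}$ and $\Psi_4^0-r\Phi_{-2}|_{\scri}\in\A^{n+\delta}$. Moreover, $\tilde Q_{-2}=\frac1{24}\ebar^4\tilde Q_2$.
\end{prop}
\begin{proof}
On $\scri$ we have $\psi_k=t^{k-2}\Psi_k^0$. By \eqref{zw} and \eqref{defPhi},
\[
\big|r\Phi_{-2}-\Psi_4^0\big|\lesssim t^{-\delta+\epsilon}\big(|\Psi_4^0|+t^{-1}|\Psi_3^0|\big).
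\]
Suppose that $N\in\A^j$ with $j>0$. By \eqref{evol} and interpolation, $\partial_tN+r\Phi_{-2}\in\A^{j+1+\delta}$. Since $N\to0$, integration from $t=\infty$ gives $N\in\A^{\min(j+\delta,n-1)}$. Starting from $j=\nu/2$ and iterating, we obtain the first two claims.

By \eqref{onScri}, they hold with $n=5$. Thus $\Psi_3^0\in\A^4$ and $\Psi_4^0\in\A^5$, and \eqref{zw} gives $W\in\A^4$. Let $c$ denote various functions of $\omega$ alone. We know from Proposition \ref{curv} that $\Psi_2^0\to-M$. Integrating $\partial_t\bar\sigma^0=N$ and the equations \eqref{evol} for $k=2$ and $k=1$, we find
\[
\sigma^0\in c+\A^3,\qquad\Psi_2^0\in-M+\A^3,\qquad\Psi_1^0\in c+\A^2 .
\]
We also have the weak bounds $L\in\A^{\delta-1}$ and $\Psi_0^0\in\A^{\delta-2}$. With these, the leading coefficient of \eqref{transverse} gives $\Psi_1^0+3L\Psi_2^0\in\A^2$, and so $L\in c+\A^2$. The identity $p_0(L)=(1-LW)^2\phi$ then yields
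\[
\Psi_0^0-\phi\in c+\A^2 .
\]
On the other hand, \eqref{evol} gives
\[
\partial_t^4\Psi_0^0-\eth^4\Psi_4^0=3\partial_t^3(\sigma^0\Psi_2^0)+2\eth\partial_t^2(\sigma^0\Psi_3^0)+\eth^2\partial_t(\sigma^0\Psi_4^0)\in\A^6 .
\]
Consequently $\partial_t^4\phi-\eth^4(r\Phi_{-2})\in\A^{5+\delta}$ on $\scri$. Comparing the coefficients of $t^{-5}$ by means of \eqref{onScri}, we get $\frac34\tilde Q_2=\frac12\eth^4\tilde Q_{-2}$. Since $\ebar^4\eth^4=36$ on $\Y_{-2,2}$, the last claim follows.
\end{proof}

\subsection{Proof of the main results}
By Propositions \ref{amp2} and \ref{amp4}, $\tilde Q_2=-\frac{64}5Q$ and $\tilde Q_{-2}=-\frac8{15}\ebar^4Q$. So \eqref{exp6} is the estimate of Theorem \ref{thm1}, after decreasing $\delta$. The statement on $\Psi_4^0$ follows from \eqref{onScri} and Proposition \ref{amp4} with $n=5$.

If $Q=0$, both $\tilde Q_{\pm2}$ vanish, and \eqref{exp7} is the estimate of Theorem \ref{thm2}. It gives $r\Phi_{-2}=O(t^{-6})$ on $\scri$. Proposition \ref{amp4} with $n=6$ then shows that $\Psi_4^0=O(t^{-6})$. The last assertion of Theorem \ref{thm2} is contained in Proposition \ref{amp2}.

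In the situation of Corollary \ref{coro}, the region $\{t\leq3,\ r\geq R_0\}$ lies in the development of the Kerr end. By local uniqueness for the Einstein equations, it is isometric to a subset of the large radius region of Kerr. Every future complete null geodesic which stays in that region ends on $\scri$. Thus (H3) holds with a Kerr exterior, and Theorem \ref{thm2} applies.\qed

\begin{thebibliography}{99}\small
\bibitem{AAG} Y. Angelopoulos, S. Aretakis, D. Gajic, Late-time asymptotics for the wave equation on spherically symmetric, stationary spacetimes, Adv. Math. 323 (2018).
\bibitem{BCR} P. Bizo\'n, T. Chmaj, A. Rostworowski, Late-time tails of a self-gravitating massless scalar field, revisited, Class. Quantum Grav. 26 (2009).
\bibitem{CD} P. Chru\'sciel, E. Delay, On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications, M\'em. Soc. Math. Fr. 94 (2003).
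\bibitem{CMS} P. Chru\'sciel, M. MacCallum, D. Singleton, Gravitational waves in general relativity XIV, Phil. Trans. R. Soc. A 350 (1995).
\bibitem{DHRT} M. Dafermos, G. Holzegel, I. Rodnianski, M. Taylor, The non-linear stability of the Schwarzschild family of black holes, arXiv:2104.08222.
\bibitem{FGS} J. Frauendiener, A. Goodenbour, C. Stevens, The non-linear perturbation of a black hole by gravitational waves. III. Newman--Penrose constants, arXiv:2301.05268.
\bibitem{FS} H. Friedrich, B. Schmidt, Conformal geodesics in general relativity, Proc. R. Soc. A 414 (1987).
\bibitem{GK2} D. Gajic, L. Kehrberger, On the relation between asymptotic charges, the failure of peeling and late-time tails, arXiv:2202.04093.
\bibitem{GK} D. Gajic, L. Kehrberger, Linear and nonlinear late-time tails on dynamical black hole spacetimes via time integrals, arXiv:2511.23242.
\bibitem{GHP} R. Geroch, A. Held, R. Penrose, A space-time calculus based on pairs of null directions, J. Math. Phys. 14 (1973).
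\bibitem{GKS} E. Giorgi, S. Klainerman, J. Szeftel, Wave equations estimates and the nonlinear stability of slowly rotating Kerr black holes, arXiv:2205.14808.
\bibitem{GWS} R. G\'omez, J. Winicour, B. Schmidt, Newman--Penrose constants and the tails of self-gravitating waves, Phys. Rev. D 49 (1994).
\bibitem{Gurriaran} S. Gurriaran, Non-linear instability of the Kerr Cauchy horizon near $i_+$, arXiv:2603.17911.
\bibitem{HintzPrice} P. Hintz, A sharp version of Price's law for wave decay on asymptotically flat spacetimes, Comm. Math. Phys. 389 (2022).
\bibitem{Hintz} P. Hintz, Nonlinear stability of subextremal Kerr black holes, arXiv:2606.28253.
\bibitem{KS} S. Klainerman, J. Szeftel, Kerr stability for small angular momentum, Pure Appl. Math. Q. 19 (2023).
\bibitem{LO} J. Luk, S.-J. Oh, Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions, arXiv:2404.02220.
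\bibitem{LS} J. Luk, J. Sbierski, The formation of a weak null singularity in the interior of generic rotating black holes, arXiv:2604.04877.
\bibitem{MZ} S. Ma, L. Zhang, Sharp decay for Teukolsky equation in Kerr spacetimes, Comm. Math. Phys. 401 (2023).
\bibitem{MW} T. M\"adler, J. Winicour, Bondi--Sachs formalism, Scholarpedia 11 (2016).
\bibitem{MTT} J. Metcalfe, D. Tataru, M. Tohaneanu, Price's law on nonstationary spacetimes, Adv. Math. 230 (2012).
\bibitem{Millet} P. Millet, Optimal decay for solutions of the Teukolsky equation on the Kerr metric for the full subextremal range $|a|<M$, arXiv:2302.06946.
\bibitem{Nerozzi} A. Nerozzi, C. Beetle, M. Bruni, L. Burko, D. Pollney, Towards wave extraction in numerical relativity: the quasi-Kinnersley frame, arXiv:gr-qc/0407013.
\bibitem{NP} E. Newman, R. Penrose, New conservation laws for zero rest-mass fields in asymptotically flat space-time, Proc. R. Soc. A 305 (1968).
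\bibitem{NU} E. Newman, T. Unti, Behavior of asymptotically flat empty spaces, J. Math. Phys. 3 (1962).
\bibitem{Penrose} R. Penrose, Zero rest-mass fields including gravitation: asymptotic behaviour, Proc. R. Soc. A 284 (1965).
\bibitem{PR} R. Penrose, W. Rindler, Spinors and space-time, Vol. 1, Cambridge University Press, 1984.
\bibitem{Price} R. Price, Nonspherical perturbations of relativistic gravitational collapse I, II, Phys. Rev. D 5 (1972).
\bibitem{Ro1} A. Rostworowski, Nonlinear gravitational tails, arXiv:2612.00198.
\bibitem{Ro2} Nonlinear gravitational tails of Minkowski spacetime: mimickers, spacetime formulae, and the curvature origin of second-order black hole tails, arXiv:2612.11693.
\bibitem{Sachs} R. Sachs, Gravitational waves in general relativity VIII, Proc. R. Soc. A 270 (1962).
\bibitem{SW} J. Stewart, M. Walker, Perturbations of space-times in general relativity, Proc. R. Soc. A 341 (1974).
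\bibitem{Szeftel} J. Szeftel, Kerr stability in the full subextremal range, arXiv:2609.40068.
\bibitem{Tataru} D. Tataru, Local decay of waves on asymptotically flat stationary space-times, Amer. J. Math. 135 (2013).
\bibitem{Teukolsky} S. Teukolsky, Perturbations of a rotating black hole I, Astrophys. J. 185 (1973).
\end{thebibliography}
\end{document}
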